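\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
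\newcommand{\fP}{\mathfrak{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hst}{h_{\mathrm{st}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Curves of fixed genus dominated by Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11G18, Secondary: 11F11, 11G10, 14G35}
\keywords{Shimura curve, modular degree, Faltings height, component group}

\begin{abstract}
Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen asked whether only finitely many curves of a given genus $g\ge 2$ are dominated by Shimura curves over $\Q$. We show that this is so, over every number field, for the curves $X_0^D(N)$ and $X_1^D(N)$, with both the discriminant $D$ and the level $N$ varying. We deduce it from a lower bound, in terms of the Faltings height, for the degree of a homomorphism from the Jacobian of such a curve to a simple abelian variety. The bound is uniform in $D$ and $N$, it applies to old quotients, and its exponent is optimal.
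\end{abstract}

\maketitle

\section{Introduction}

By the theorem of de Franchis and Severi, a fixed curve dominates only finitely many curves of genus at least two. Infinite families of curves can behave very differently. Every elliptic curve over $\Q$ is dominated by some $X_1(N)$, and by Belyi's theorem every curve over $\overline{\Q}$ is the compactified quotient of the upper half-plane by a subgroup of finite index in $\mathrm{SL}_2(\Z)$. Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen conjectured that the curves $X_1(N)$ nevertheless dominate only finitely many curves over $\Q$ of each genus $g\ge2$ \cite[Conjecture 1.1]{BGGP}. They proved this for curves whose differentials pull back to the new subspace, and for certain restricted sets of levels. Their method recovers a curve from the first few Fourier coefficients of its differentials.

In \cite[\S 9]{BGGP} they asked whether there is a similar finiteness theorem for the Shimura curves attached to orders in a fixed or varying indefinite quaternion algebra over $\Q$. These curves have no cusps, so their differentials have no Fourier expansions. We answer the question for Eichler orders and the corresponding $\Gamma_1$-covers, with the algebra varying.

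Let $D$ be the discriminant of an indefinite quaternion algebra over $\Q$, and let $N\ge1$ be prime to $D$. We write $X_0^D(N)$ and $X_1^D(N)$ for the canonical models over $\Q$ of the Shimura curves of discriminant $D$ with level structures of type $\Gamma_0(N)$ and $\Gamma_1(N)$. Our concern is with $D>1$, but we allow $D=1$ because the proof passes through that case. All curves are smooth, projective and geometrically connected.

\begin{definition}
A curve $C$ over a number field $k$ is \emph{quaternionic} if there is a non-constant morphism $X_1^D(N)_k\to C$ over $k$ for some $D$ and $N$.
\end{definition}

In particular, a curve dominated by some $X_0^D(N)_k$ is quaternionic. Our main result is the following.

\begin{theorem}\label{main}
For every number field $k$ and every $g\ge2$, there are only finitely many $k$-isomorphism classes of quaternionic curves of genus $g$ over $k$.
\end{theorem}

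\begin{corollary}\label{gonality}
For every number field $k$ and every $G$, only finitely many quaternionic curves over $k$ have genus at least $2$ and geometric gonality at most $G$.
\end{corollary}

Let $\vol(X)$ be the hyperbolic area of a Shimura curve $X$. By the Riemann--Hurwitz formula, a map from $X$ to a curve of genus at least two has degree at most $\vol(X)/4\pi$. We shall show that so small a degree forces the target to have bounded height. This is really a statement about Jacobians.

\begin{definition}\label{defdegree}
Let $J=\Jac(X)$, identified with its dual, and let $\alpha\colon J\to B$ be a surjective homomorphism onto an abelian variety of dimension $r$. The \emph{degree} and the \emph{normalized degree} of $\alpha$ are
\[
\delta(\alpha)=\deg\bigl(\alpha\alpha^\vee\colon B^\vee\to B\bigr)^{1/2},
\qquad
\Delta(\alpha)=\frac{\delta(\alpha)}{\vol(X)^r}.
\]
\end{definition}

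If $\alpha$ comes from a map of $X$ to an elliptic curve, then $\delta(\alpha)$ is the degree of that map. We write $h(B)$ for the Faltings height of an abelian variety $B$ over $\Q$, computed with its N\'eron model over $\Z$.

\begin{theorem}\label{degree}
For every $r\ge1$ and $\eps>0$ there is a constant $c(r,\eps)>0$ with the following property. Let $B$ be a $\Q$-simple abelian variety of dimension $r$, and let $\alpha\colon\Jac(X_1^D(N))\to B$ be a non-zero homomorphism over $\Q$, for any $D$ and $N$. Then
\[
\Delta(\alpha)\ \ge\ c(r,\eps)\,e^{(2-\eps)h(B)}.
\]
\end{theorem}

The exponent $2$ cannot be increased (Example~\ref{sharp}). To prove Theorem~\ref{degree}, we remove primes from $D$ two at a time by comparing character groups, until we arrive at a curve with a cusp. Two points need new arguments.

First, each step replaces $B$ by an isogenous variety and costs the orders of two component groups. The number of steps is unbounded, and no uniform isogeny bound is known for $r>1$. We keep the endomorphism ring maximal throughout, and we show that three fixed members of the isogeny class control all the component groups that can occur (Proposition~\ref{tamagawa}).

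Second, $N$ may have arbitrarily many prime factors at which $B$ has good reduction. An oldform with integral Fourier coefficients can then have arbitrarily small normalized Petersson norm (Example~\ref{depleted}). The formal group of $B$ gives a stronger integrality property, and this is enough to bound the norm from below independently of $N$ (Proposition~\ref{modular}).

\begin{remark}
We do not treat orders other than Eichler orders, or quaternion algebras over larger totally real fields. Nor do we prove finiteness over $\overline{\Q}$: the constants in \S\ref{secfinite} depend on $[k:\Q]$.
\end{remark}

Several of our tools are well established. The relation between heights and modular degrees goes back to Frey; see \cite{vK} for abelian varieties of $\mathrm{GL}_2$-type. Brunault \cite{Bru} compared an upper and a lower bound for the modular degree to show that only finitely many elliptic curves over $\Q$ are parametrized by modular units of level their conductor. The comparison of degrees on different Shimura curves is due to Ribet and Takahashi \cite{RT} for elliptic curves at their minimal level. It rests on Ribet's work \cite{Rib} and was refined by Pasten \cite{Pas}. For quotients of higher dimension we use the method of Conrad and Stein \cite{CS}. Our use of formal groups follows Honda \cite{Hon} and the proof of the integrality of the Manin constant \cite{Edi}. Parametrizations of elliptic curves by classical modular curves of non-minimal level were recently studied by Jeon and Kwon \cite{JK}. For the finiteness of the Shimura curves themselves in bounded gonality, see \cite{Abr,Qiu}.

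\section{Abelian varieties associated with Shimura curves}

Until \S\ref{secfinite}, implied constants depend only on $\eps$, on the dimensions of the abelian varieties involved, and on the degree of their field of definition. The letter $\kappa$ denotes an exponent that depends only on the dimensions and may change from line to line.

\subsection{Simple quotients}\label{simple}

Let $L$ be square-free and prime to $DN$. We write $X^D(N,L)$ for the Shimura curve of discriminant $D$ and level $\Gamma_1(N)\cap\Gamma_0(L)$, and $J^D(N,L)$ for its Jacobian. By the theorems of Eichler--Shimura, Jacquet--Langlands and Faltings, $J^D(N,L)$ is isogenous over $\Q$ to a product of the varieties $A_f$ attached to newforms $f$ of weight two. Each $A_f$ is $\Q$-simple, and $\End_\Q(A_f)\otimes\Q$ is the coefficient field of $f$, which has degree $\dim A_f$. The isogeny class of $A_f$ determines the Galois orbit of $f$ (see \cite[\S3.1]{BGGP}).

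Thus a $\Q$-simple quotient $B$ of dimension $r$ comes with a field $K=\End_\Q(B)\otimes\Q$ of degree $r$ and a newform $f=\sum a_nq^n$ with coefficients in $K$. We write $M$ for the level of $f$, $\chi$ for its character modulo $M$, $\cO$ for the ring of integers of $K$, and $d_K$ for its discriminant.

\begin{definition}
We denote by $\cS$ the set of isomorphism classes of abelian varieties $B'$ over $\Q$ that are isogenous to $B$ and satisfy $\End_\Q(B')=\cO$.
\end{definition}

Since $K$ is commutative, the identification of $\End_\Q(B')\otimes\Q$ with $K$ does not depend on the isogeny. The set $\cS$ is non-empty, and it is finite by \cite{Fal}.

\subsection{The degree of a homomorphism}

We normalize $h(B)$ so that $e^{-2h(B)}$ is the covolume in $\C^r$ of the period lattice of a basis $\omega_1,\dots,\omega_r$ of the N\'eron differentials. We give the holomorphic differentials on $X$ the inner product $\langle\omega,\omega'\rangle=\frac i2\int_{X(\C)}\omega\wedge\overline{\omega'}$. The dual metric on $\Lie(J_\C)$ is the Riemann form of the principal polarization. For a homomorphism $\alpha$ of polarized complex abelian varieties, let $|\alpha|$ be the operator norm of its differential $d\alpha$.

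\begin{lemma}\label{basic}
Let $\alpha\colon J\to B$ be as in Definition~\ref{defdegree}, defined over $\Q$.
\begin{enumerate}
\item If $\gamma\colon B\to B'$ is an isogeny, then $\delta(\gamma\alpha)=\deg(\gamma)\,\delta(\alpha)$.
\item If $\rho\colon X'\to X$ is the covering given by a smaller level subgroup, then $\Delta(\alpha\rho_*)=\Delta(\alpha)$.
\item For every polarization of $B$, we have $\delta(\alpha)\le|\alpha|^{2r}$.
\item We have $\det\langle\alpha^*\omega_i,\alpha^*\omega_j\rangle=\delta(\alpha)\,e^{-2h(B)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear, and (2) follows from $\rho_*\rho^*=\deg\rho$. Let $\lambda$ be a polarization of $B$. The endomorphism $\alpha\alpha^\vee\lambda$ has differential $d\alpha\circ(d\alpha)^*$, so
\[
\det\bigl(d\alpha\circ(d\alpha)^*\bigr)=\delta(\alpha)\,(\deg\lambda)^{1/2}.
\]
This gives (3). For a $\lambda$-orthonormal basis of differentials on $B$, the left side is the Gram determinant of their pullbacks, and $(\deg\lambda)^{1/2}$ is the covolume of their period lattice. The ratio of these two numbers does not depend on the basis. This gives (4).
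\end{proof}

\subsection{Height estimates}

Let $\hst$ denote the stable Faltings height. It is additive on products, invariant under duality, and bounded below in terms of the dimension. An isogeny of degree $n$ changes $h$ and $\hst$ by at most $\frac12\log n$, and $\hst(B)\le h(B)$. For $B$ over $\Q$, put $H(B)=\max(2,h(B))$. We use the following known results.

\begin{theorem}\label{known}
Let $P$ be an abelian variety over a number field $k$, and put $H=\max(2,\hst(P))$.
\begin{enumerate}
\item \textup{(Gaudron--R\'emond \cite[Th\'eor\`emes 1.1, 1.4]{GR})} The variety $P$ has a polarization over $k$ of degree $\ll H^\kappa$. If $P'$ is $k$-isogenous to $P$, then there is a $k$-isogeny $P\to P'$ of degree $\ll H^\kappa$.
\item \textup{(Masser--W\"ustholz \cite{MW})} If $P$ is principally polarized, with Rosati involution $\dagger$, then the form $\Tr(xy^\dagger)$ on $\End(P_{\bar k})$ has discriminant $\ll H^\kappa$. Here $\Tr$ is the trace on $H_1$.
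\item \textup{(Pazuki \cite[Theorem 1.1]{Paz}; see also \cite{HP})} If $k=\Q$, then the sum of $\log p$ over the primes of bad reduction of $P$ is $\ll H(P)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{short}
With the same notation, let $\lambda$ be any polarization of $P$ over $k$. Then $\End_k(P)\otimes\Q$ is spanned by endomorphisms $x\in\End_k(P)$ that satisfy $|x^\sigma|\ll(H\deg\lambda)^\kappa$ for every embedding $\sigma\colon k\to\C$.
\end{lemma}

\begin{proof}
An involution has determinant $\pm1$. So, for any polarization, the forms $\Tr(xy^\dagger)$ and $\Tr(xy)$ have the same discriminant up to sign. By Zarhin's trick, $Z=(P\times P^\vee)^4$ has a principal polarization. The lattice $\End(P_{\bar k})$ is an orthogonal direct summand of $\End(Z_{\bar k})$ for the integral form $\Tr(xy)$. Hence its discriminant is $\ll H^\kappa$, by Theorem~\ref{known}(2).

Now let $\dagger$ belong to $\lambda$. We have $\Tr(xx^\dagger)\ge1/\deg\lambda$ for $x\neq0$. By Minkowski's second theorem, all successive minima of $\End(P_{\bar k})$ are $\ll(H\deg\lambda)^\kappa$. The Galois group of $k$ acts isometrically on this lattice through a finite group of bounded order. Summing over that group gives a spanning set of $\End_k(P)\otimes\Q$ with the same bound. Finally, $|x^\sigma|^2\le\Tr(xx^\dagger)$.
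\end{proof}

\begin{corollary}\label{sizes}
If $B,B'\in\cS$, then
\[
h(B')=h(B)+O(\log H(B)),\qquad |d_K|\ll H(B)^\kappa,\qquad \log M\ll H(B).
\]
\end{corollary}

\begin{proof}
The first estimate follows from Theorem~\ref{known}(1). By that result and Lemma~\ref{short}, $K$ has a basis of algebraic integers whose conjugates are all $\ll H(B)^\kappa$. This gives the second. The conductor of $B$ is $M^r$ by Carayol's theorem, and its exponents are bounded in terms of $r$ \cite{BK}. So the third estimate follows from Theorem~\ref{known}(3).
\end{proof}

\section{Component groups in an isogeny class}

For an abelian variety $B$ over $\Q$, let $\Phi_p(B)$ be the order of the geometric component group of its N\'eron model at $p$. In this section, $B$ has purely toric reduction at every prime dividing $D$. The first lemma is of a known type (see \cite{HP}), and we include a short derivation.

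\begin{lemma}\label{single}
We have $\prod_{p\mid D}\Phi_p(B)\ll e^{\eps H(B)}$.
\end{lemma}

\begin{proof}
Put $r=\dim B$. Choose a principal polarization of $Z=(B\times B^\vee)^4$ and a number field $k$ over which $Z$ is semistable. The formula of de Jong and Shokrieh \cite[Theorem A]{dJS} implies that
\[
\frac1{[k:\Q]}\sum_{v\nmid\infty}I_v\log\Nm v\ \le\ \hst(Z)+O_r(1).
\]
Here $I_v$ is the mean of the squared length over the Voronoi cell of the monodromy lattice of $Z$ at $v$. Suppose that $v$ lies over $p\mid D$ with ramification index $e_v$. The lattice then has rank $8r$ and discriminant $e_v^{8r}\Phi_p(B)^8$. Comparing the cell with a ball of the same volume gives $I_v\gg_r e_v\Phi_p(B)^{1/r}$. Hence
\[
\sum_{p\mid D}\Phi_p(B)^{1/r}\log p\ \ll_r\ H(B).
\]
Let $\eta>0$ and $x\ge1$. If $p\ge e^{r/\eta}$, then $\log x\le rx^{1/r}\le\eta x^{1/r}\log p$. For each of the finitely many smaller primes, $\log x\le\eta x^{1/r}\log p+O_{r,\eta}(1)$. Take $x=\Phi_p(B)$, sum over $p\mid D$, and choose $\eta$ small.
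\end{proof}

We need the same bound when a different member of $\cS$ is used at each prime.

\begin{proposition}\label{tamagawa}
Let $B\in\cS$, and put $c_p=\max_{B'\in\cS}\Phi_p(B')$ for $p\mid D$. There are $B_1,B_2,B_3\in\cS$ such that
\[
c_p\le\bigl(\Phi_p(B_1)\Phi_p(B_2)\Phi_p(B_3)\bigr)^4\qquad\text{for all }p\mid D.
\]
Consequently $\prod_{p\mid D}c_p\ll e^{\eps H(B)}$.
\end{proposition}

\begin{proof}
For a prime $\fl$ of $\cO$, the Tate module $V_\fl(B)$ has dimension two over $K_\fl$. The homothety classes of Galois-stable $\cO_\fl$-lattices form a subtree $\cT_\fl$ of the Bruhat--Tits tree. Each $B'\in\cS$ determines a vertex of every $\cT_\fl$. Conversely, every family of vertices that agrees with that of $B$ for almost all $\fl$ arises in this way. Since $\cS$ is finite, each $\cT_\fl$ is finite and almost all of them are single points.

Choose a longest path in $\cT_\fl$. Let $e_\fl$ be its length, let $x_\fl$ and $y_\fl$ be its ends, and let $z_\fl$ be the vertex on it at distance $\lfloor e_\fl/2\rfloor$ from $x_\fl$. Let $B_1,B_2,B_3\in\cS$ have the vertices $(x_\fl)$, $(y_\fl)$, $(z_\fl)$. These choices do not involve $p$.

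Fix $p\mid D$, and write the $p$-adic uniformization of $B'\in\cS$ as $T/Y$. The component group is the cokernel of the valuation map $Y\to X_*(T)$, which is an injection of invertible $\cO$-modules. Let $b_\fl(B')$ be the length of this cokernel at $\fl$, so that
\[
\Phi_p(B')=\prod_\fl(\Nm\fl)^{b_\fl(B')}.
\]
Consider an isogeny from $B'$ whose kernel is isomorphic to $\cO/\fl$. If the kernel is $T[\fl]$, the isogeny enlarges $X_*(T)$ by length one at $\fl$ and is bijective on $Y$. Otherwise it enlarges $Y$ by length one at $\fl$ and is bijective on $X_*(T)$. Division by $B'[\fl]$ enlarges both. It follows that $b_\fl$ is a non-negative function on the vertices of $\cT_\fl$ that changes by $\pm1$ along each edge, and that each vertex has at most one neighbor where $b_\fl$ is larger.

Thus $b_\fl$ has no local minimum in the interior of our path. It therefore increases strictly towards $z_\fl$ along one of the two halves, and so $b_\fl(z_\fl)\ge\lfloor e_\fl/2\rfloor$. If $e_\fl=1$, then $b_\fl(x_\fl)+b_\fl(y_\fl)\ge1$. In all cases the sum $s_\fl=b_\fl(x_\fl)+b_\fl(y_\fl)+b_\fl(z_\fl)$ satisfies $e_\fl\le3s_\fl$. Every vertex $w$ of $\cT_\fl$ lies within distance $e_\fl$ of $x_\fl$, whence
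\[
b_\fl(w)\le b_\fl(x_\fl)+e_\fl\le4s_\fl .
\]
This proves the first assertion. The second follows from Lemma~\ref{single} applied to $B_1,B_2,B_3$, together with Corollary~\ref{sizes}.
\end{proof}

\section{Degrees of homomorphisms from $J_1(N)$}

In this section $D=1$ and $N\ge5$. We fix $B\in\cS$ and a non-zero homomorphism $\alpha\colon J_1(N)\to B$ over $\Q$. The level $M$ of $f$ divides $N$, and we assume nothing about $N/M$.

\subsection{Integrality of the old coefficients}

Up to isomorphism over $\Q$, we may take for $X_1(N)$ the model that classifies embeddings of $\mu_N$. It extends to a smooth, non-proper curve over $\Z$ in which the cusp $\infty$ is a section with completion $\Z[[q]]$ \cite[\S\S9.3, 12.3]{DI}. Let $t\colon X_1(N)\to B$ be the map that induces $\alpha$ and sends $\infty$ to $0$. Let $\cB$ be the N\'eron model of $B$, and let $\widehat\cB$ be its formal group. By the N\'eron mapping property, $t$ defines a point
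\[
t(q)\in\widehat\cB\bigl(q\Z[[q]]\bigr).
\]

The space $\Lie(B)$ has dimension one over $K$. We identify it with $K$, so that $\Lie(\cB)$ becomes a fractional ideal $\fb$. Each embedding $\sigma\colon K\to\C$ is then an invariant differential $\omega_\sigma$ on $B_\C$. Write $\log t(q)=\sum_{n\ge1}b_nq^n$ with $b_n\in K$. Then
\[
t^*\omega_\sigma=\sum_{n\ge1}n\,\sigma(b_n)\,q^n\,\frac{dq}q .
\]
This cusp form has the same Hecke eigenvalues as $f^\sigma$ away from $N$. By the theory of newforms, there are $\gamma_d\in K$, not all zero, such that
\begin{equation}\label{expansion}
\log t(q)=\sum_{d\mid N/M}\gamma_d\,F(q^d),\qquad F(q)=\sum_{n\ge1}\frac{a_n}{n}q^n .
\end{equation}
Let $\cU$ be the set of prime-to-$M$ parts of the integers $d$ with $\gamma_d\ne0$. For $u\in\cU$, let $d(u)$ be the least such $d$ whose prime-to-$M$ part is $u$. For a prime $p$, put
\[
P_p(z)=1-\frac{a_p}{p}z+\frac{\chi(p)}{p}z^2,
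\qquad\text{so that}\qquad
P_p(z)^{-1}=\sum_{j\ge0}\frac{a_{p^j}}{p^j}z^j .
\]

\begin{lemma}\label{integral}
For every $u\in\cU$, we have $\gamma_{d(u)}\in\fb$.
\end{lemma}

\begin{proof}
Fix a prime $\ell$. Let $R$ be the ring of Witt vectors of $\overline\F_\ell$, and put $\fb_R=\fb\otimes_\Z R$. It suffices to show that $\gamma_{d(u)}\in\fb_R$. The logarithm is injective on $\widehat\cB(qR[[q]])$. Let $\cM$ be its image. As the logarithm is the identity to first order, the lowest non-zero coefficient of a series in $\cM$ lies in $\fb_R$.

The group $\cM$ is stable under $\cO$ and under division by primes other than $\ell$. It is also stable under the substitutions $V_p\colon q\mapsto q^p$, and $q\mapsto\zeta q$ for roots of unity $\zeta$ of order prime to $\ell$. Hence, for $p\neq\ell$, it is stable under $P_p(V_p)$, and under the operation of keeping only the terms $q^n$ with a prescribed value of $v_p(n)$.

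Let $S$ be the set of primes dividing $N\ell$, and let $F^S$ be the sum of the terms of $F$ whose index is prime to $N\ell$. Put
\[
G=\Bigl(\prod_{p\in S,\ p\ne\ell}P_p(V_p)\Bigr)\log t(q)\ \in\ \cM .
\]
By \eqref{expansion},
\begin{equation}\label{stripped}
P_\ell(V_\ell)\,G=\sum_d\gamma_d\,F^S(q^d).
\end{equation}

\emph{Case 1: $\ell\mid M$.} Keep only the terms $q^n$ of $G$ for which $v_p(n)=v_p(u)$ for all $p\in S$ not dividing $M$. The resulting series lies in $\cM$. By \eqref{stripped}, it is the sum of the series $\gamma_d\,P_\ell(V_\ell)^{-1}F^S(q^d)$ over the $d$ with prime-to-$M$ part $u$. Its lowest term is $\gamma_{d(u)}q^{d(u)}$, so $\gamma_{d(u)}\in\fb_R$.

\emph{Case 2: $\ell\nmid M$.} The polynomial $\ell P_\ell$ has coefficients in $\cO$. Hence $\ell P_\ell(V_\ell)G=\log y$ for some $y\in\widehat\cB(qR[[q]])$. By \eqref{stripped}, the coefficients of $\log y$ are $\ell$-adically bounded. The logarithm maps $\widehat\cB(\ell^2qR[[q]])$ onto $\ell^2q\,\fb_R[[q]]$, so $[\ell^j]y\equiv0\pmod\ell$ for large $j$.

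Now $B$ has good reduction at $\ell$. The reduction of $y$ is therefore a point of a finite group scheme with values in the integral domain $\overline\F_\ell[[q]]$, and it vanishes at $q=0$. So it is zero, and $y\in\widehat\cB(\ell qR[[q]])$. The part of degree $m$ of the logarithm has coefficients in $m^{-1}\Z$, because its partial derivatives are integral. Since $\ell^m/m\in\ell\Z_\ell$, we get $\log y\in\ell\,\fb_R[[q]]$. Thus all coefficients of \eqref{stripped} lie in $\fb_R$. For $d\mid N/M$, the coefficient of $q^d$ is $\gamma_d$.
\end{proof}

\subsection{Petersson norms of oldforms}

Fix an embedding $\sigma$, and use it to regard $f$ and the $P_p$ as having complex coefficients. For a finite set $S$ of primes, we integrate over the torus of points $z=(z_p)_{p\in S}$ with $|z_p|=1$, using the Haar measure of mass one. If all prime factors of $n$ lie in $S$, put $z^n=\prod_pz_p^{v_p(n)}$. Define
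\[
w_p(z_p)=\frac{|P_p(z_p)|^{-2}}{\int|P_p|^{-2}},\qquad w_S=\prod_{p\in S}w_p .
\]
The reciprocal roots of $P_p$ have absolute value at most $p^{-1/2}$. Hence $\log|P_p|$ is $O(p^{-1/2})$ on the unit circle and has mean zero, and so
\begin{equation}\label{moments}
\int|P_p|^{-2}=1+O(1/p),\qquad\int w_p^{-2}=1+O(1/p).
\end{equation}
Since $|a_{p^j}|/p^j\le(j+1)p^{-j/2}$, the $j$-th Fourier coefficient of $w_p$ is $O\bigl((|j|+1)p^{-|j|/2}\bigr)$. For $j\ne0$, it is therefore at most $p^{-1/3}$ in absolute value once $p$ exceeds some $p_0$. All these constants are absolute.

The next lemma is a lower bound for a quadratic form of the kind that occurs in G\'al's GCD sums \cite{Gal}.

\begin{lemma}\label{gram}
There is an absolute constant $c>0$ such that, for every $S$ and every polynomial $Q=\sum_ux_uz^u$ with at most $m$ terms,
\[
\int|Q|^2w_S\ \ge\ \frac cm\sum_u|x_u|^2 .
\]
\end{lemma}

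\begin{proof}
Put $E=\sum_u|x_u|^2=\int|Q|^2$ and $y=\max(p_0,8m^3)$. Write $S=S_1\sqcup S_2$, where $S_1$ consists of the primes of $S$ that are at most $y$. Fix the variables in $S_1$. Then $Q$ is a combination of at most $m$ distinct monomials in the remaining variables. Their Gram matrix for the weight $w_{S_2}$ has diagonal entries $1$, and its other entries are at most $y^{-1/3}\le1/(2m)$ in absolute value. Its eigenvalues are thus at least $\frac12$. Therefore
\[
\int|Q|^2w_S\ge\tfrac12I,\qquad\text{where}\quad I=\int|Q|^2w_{S_1}.
\]
By \eqref{moments} and Mertens' theorem, $\int w_{S_1}^{-2}\ll(\log y)^{O(1)}\ll m$. Also $|Q|^2\le mE$ everywhere. H\"older's inequality now gives
\[
E^3\le I^2\int|Q|^2w_{S_1}^{-2}\ll I^2m^2E .
\]
Hence $I\gg E/m$.
\end{proof}

\begin{lemma}\label{norm}
For every $\sigma$, we have
\[
\frac{\|t^*\omega_\sigma\|^2}{\vol(X_1(N))}\ \gg\ M^{-\eps}\cdot\frac1{\#\cU}\sum_{u\in\cU}|\sigma(\gamma_{d(u)})|^2 .
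\]
\end{lemma}

\begin{proof}
We drop $\sigma$ from the notation. By the Rankin--Selberg method, the left side is an absolute constant times the residue of $\sum_n|b_n|^2n^{-s}$ at $s=0$. The same holds for the normalized norm $\nu_f=\|f\,dq/q\|^2/\vol(X_1(M))$, with $a_n/n$ in place of $b_n$.

Let $S$ be the set of primes dividing $N$. By \eqref{expansion}, the two Dirichlet series have the same factor away from $S$. Their factors at $S$ converge near $s=0$, and Parseval's identity computes their values there. We obtain
\begin{equation}\label{RS}
\frac{\|t^*\omega\|^2}{\vol(X_1(N))}=\nu_f\int|Q|^2w_S,\qquad Q(z)=\sum_d\gamma_dz^d .
\end{equation}
The theorem of Hoffstein and Lockhart \cite{HL}, with Siegel's theorem when $f$ has complex multiplication, gives $\nu_f\gg M^{-\eps}$.

Let $S'$ be the set of primes dividing $M$. Write $Q=\sum_{u\in\cU}Q_uz^u$, where $Q_u$ involves only the variables in $S'$. Apply Lemma~\ref{gram} to the variables in $S\setminus S'$, and then integrate over those in $S'$. This gives
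\[
\int|Q|^2w_S\ge\frac c{\#\cU}\sum_{u\in\cU}\int|Q_u|^2w_{S'} .
\]
By the minimality of $d(u)$, the coefficient of $z^{d(u)/u}$ in the power series $Q_u\prod_{p\in S'}P_p^{-1}$ is $\gamma_{d(u)}$. By Parseval's identity and \eqref{moments},
\[
\int|Q_u|^2w_{S'}\ \ge\ |\gamma_{d(u)}|^2\prod_{p\mid M}\Bigl(\int|P_p|^{-2}\Bigr)^{-1}\gg M^{-\eps}|\gamma_{d(u)}|^2 .
\]
Combining these estimates and renaming $\eps$ proves the lemma.
\end{proof}

\begin{proposition}\label{modular}
For $B\in\cS$ and every non-zero $\alpha\colon J_1(N)\to B$ over $\Q$, we have $\Delta(\alpha)\gg e^{(2-\eps)h(B)}$.
\end{proposition}

\begin{proof}
Let $e_1,\dots,e_r$ be a basis of $\fb$, and let $\omega_1,\dots,\omega_r$ be the dual basis of N\'eron differentials. Then $\omega_\sigma=\sum_i\sigma(e_i)\omega_i$, and $|\det(\sigma(e_i))|^2=|d_K|(\Nm\fb)^2$. The forms $t^*\omega_\sigma$ are orthogonal, since they have distinct systems of Hecke eigenvalues. By Lemma~\ref{basic}(4),
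\[
\Delta(\alpha)\,e^{-2h(B)}\,|d_K|\,(\Nm\fb)^2=\prod_\sigma\frac{\|t^*\omega_\sigma\|^2}{\vol(X_1(N))}.
\]
By Lemma~\ref{norm} and the inequality of arithmetic and geometric means, the right side is
\[
\gg\ M^{-r\eps}\prod_{u\in\cU}|\Nm_{K/\Q}\gamma_{d(u)}|^{2/\#\cU}.
\]
Each $\gamma_{d(u)}$ is a non-zero element of $\fb$ by Lemma~\ref{integral}, so the last product is at least $(\Nm\fb)^2$. Hence $\Delta(\alpha)\gg e^{2h(B)}M^{-r\eps}|d_K|^{-1}$. Corollary~\ref{sizes} completes the proof.
\end{proof}

\section{Degrees of homomorphisms from $J^D(N,L)$}

\subsection{Character groups}

Let $P$ be an abelian variety over $\Q$ with semistable reduction at $p$. We write $\cX_p(P)$ for the character group of the torus in the geometric special fiber of its N\'eron model. Grothendieck's monodromy pairing
\[
u_P\colon\cX_p(P)\times\cX_p(P^\vee)\to\Z
\]
is functorial in $P$, and its determinant has absolute value $\Phi_p(P)$ \cite{SGA}. Thus
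\[
\cX_p(P)^\sharp=\{x\in\cX_p(P)\otimes\Q:\ u_P(x,\cX_p(P^\vee))\subseteq\Z\}
\]
contains $\cX_p(P)$ with index $\Phi_p(P)$. For a Jacobian $J$, the pairing is a positive definite form on $\cX_p(J)$. We write $\disc\Lambda$ for its discriminant on a lattice $\Lambda\subset\cX_p(J)\otimes\Q$. The following facts are essentially in \cite{CS}.

\begin{lemma}\label{toric}
Let $B$ have purely toric reduction at $p$.
\begin{enumerate}
\item If $J$ is a Jacobian that is semistable at $p$ and $\alpha\colon J\to B$ is surjective, then
\[
\disc\bigl(\alpha^*\cX_p(B)\bigr)=\delta(\alpha)\Phi_p(B),\qquad
\disc\bigl(\alpha^*\cX_p(B)^\sharp\bigr)=\frac{\delta(\alpha)}{\Phi_p(B)} .
\]
\item Let $P$ be semistable at $p$, and let $\pi\colon P\to B$ be surjective with connected kernel. If $x\in\cX_p(B)\otimes\Q$ and $\pi^*x\in\cX_p(P)$, then $x\in\cX_p(B)^\sharp$.
\end{enumerate}
\end{lemma}

\begin{proof}
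(1) Put $\theta=\alpha\alpha^\vee$. Then $u_J(\alpha^*x,\alpha^*y)=u_B(x,\theta^*y)$, so the first discriminant is $\Phi_p(B)\cdot[\cX_p(B^\vee):\theta^*\cX_p(B)]$. By $p$-adic uniformization, the degree of an isogeny of purely toric varieties is the product of the indices given by it and by its dual on character groups. Since $\theta$ is its own dual, our index is $(\deg\theta)^{1/2}=\delta(\alpha)$. The second formula follows on dividing by $\Phi_p(B)^2$.

(2) The dual $\pi^\vee$ is a closed immersion. The kernel of the induced map of tori is finite of multiplicative type, so it lifts to a subgroup of $\ker\pi^\vee$ and is trivial. Hence every $y\in\cX_p(B^\vee)$ has the form $(\pi^\vee)^*y'$ with $y'\in\cX_p(P^\vee)$. Then $u_B(x,y)=u_P(\pi^*x,y')\in\Z$.
\end{proof}

Now let $N\ge5$, write $D=D'pp'$ with $p$ and $p'$ prime, and put
\[
J=J^D(N,L),\qquad J'=J^{D'}(N,Lpp').
\]
Let $\T$ be the polynomial ring over $\Q$ on the Hecke correspondences $T_\ell$ and their transposes, for $\ell\nmid DNL$. We use the following theorem of Ribet \cite[\S4]{Rib}, in the form extended to Shimura curves by Buzzard \cite[\S\S4--5]{Buz}; see also \cite{RT}.

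\begin{theorem}\label{ribet}
The variety $J$ has purely toric reduction at the primes dividing $D$, and $J'$ is semistable at $p'$. There is an injection
\[
\iota\colon\cX_p(J)\hookrightarrow\cX_{p'}(J')
\]
that preserves the monodromy pairings. It commutes with $\T$, possibly after interchanging every $T_\ell$ with its transpose.
\end{theorem}

We recall the construction. Let $\cE$ be the class set of the definite quaternion algebra of discriminant $D'p'$ with level $\Gamma_1(N)\cap\Gamma_0(Lp)$. As $N\ge5$, all stabilizers are trivial and the models below are regular.

By the theorem of \v Cerednik and Drinfeld \cite{BC}, the special fiber of $X^D(N,L)$ at $p$ has rational components, and its dual graph is bipartite with edge set $\cE$. Orient all edges from one side to the other. Then $\cX_p(J)$, the group of cycles, lies in the subgroup of degree zero of $\Z^\cE$. The special fiber of $X^{D'}(N,Lpp')$ at $p'$ has two components, which cross at the supersingular points. These points are also indexed by $\cE$, so $\cX_{p'}(J')$ is the whole subgroup of degree zero. In both cases the monodromy pairing comes from the standard form on $\Z^\cE$, and the Hecke correspondences come from those of $\cE$.

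\begin{proposition}\label{transfer}
Let $B\in\cS$, and let $\alpha\colon J\to B$ be non-zero. There are $B'\in\cS$ and a non-zero homomorphism $\alpha'\colon J'\to B'$ over $\Q$ such that
\[
\Delta(\alpha')\le\Phi_p(B)\,\Phi_{p'}(B')\,\Delta(\alpha).
\]
\end{proposition}

\begin{proof}
The newform $f$ defines a maximal ideal $\fP$ of $\T$ with residue field $K$. It cuts out the $B$-isotypic parts of $J$ and $J'$. Transposition preserves $\fP$ and induces complex conjugation on $K$, so it preserves $\cO$. Since $\cX_p(B)$ is an invertible $\cO$-module,
\[
\Lambda=\iota\bigl(\alpha^*\cX_p(B)\bigr)\subseteq\cX_{p'}(J')
\]
is an $\cO$-stable lattice in a $K$-line of $(\cX_{p'}(J')\otimes\Q)[\fP]$. By Lemma~\ref{toric}(1) and Theorem~\ref{ribet},
\begin{equation}\label{discLambda}
\disc\Lambda=\delta(\alpha)\Phi_p(B).
\end{equation}

The $B$-isotypic part of $J'$ is isogenous to a power of $B$, and $\cX_{p'}(B)\otimes\Q$ has dimension one over $K$. Hence $\Lambda\otimes\Q=\beta^*\cX_{p'}(B)\otimes\Q$ for some non-zero $\beta\colon J'\to B$ over $\Q$. Extend $\beta$ to the $\cO$-linear homomorphism
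\[
J'\otimes_\Z\cO\to B,\qquad x\otimes a\mapsto a\beta(x).
\]
Let $\pi\colon J'\otimes_\Z\cO\to B'$ be the quotient by the identity component of its kernel. Then $B'$ is isogenous to $B$ and carries an action of $\cO$, so $B'\in\cS$. Define $\alpha'(x)=\pi(x\otimes1)$. The map $\beta$ is the composite of $\alpha'$ with an isogeny, so
\[
\Lambda\otimes\Q=\alpha'^*\cX_{p'}(B')\otimes\Q .
\]

Let $x\in\cX_{p'}(B')\otimes\Q$ satisfy $\alpha'^*x\in\Lambda$. A basis $e_1,\dots,e_r$ of $\cO$ identifies $J'\otimes_\Z\cO$ with $(J')^r$, and $\pi$ with $(e_1\alpha',\dots,e_r\alpha')$. Each component $(e_i\alpha')^*x=e_i\cdot\alpha'^*x$ of $\pi^*x$ lies in $\Lambda$, because $\Lambda$ is $\cO$-stable. So $\pi^*x$ is integral, and Lemma~\ref{toric}(2) gives $x\in\cX_{p'}(B')^\sharp$.

We have shown that $\Lambda$ is a sublattice of finite index in $\alpha'^*\cX_{p'}(B')^\sharp$. By Lemma~\ref{toric}(1),
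\[
\disc\Lambda\ge\delta(\alpha')/\Phi_{p'}(B').
\]
With \eqref{discLambda}, this gives $\delta(\alpha')\le\Phi_p(B)\Phi_{p'}(B')\delta(\alpha)$. The proposition follows, since
\[
\frac{\vol X^{D'}(N,Lpp')}{\vol X^D(N,L)}=\frac{(p+1)(p'+1)}{(p-1)(p'-1)}>1 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{degree}}

By Theorem~\ref{known}(1), there is an isogeny of degree $\ll H(B)^\kappa$ from $B$ to a member of $\cS$. Composing with it multiplies $\Delta(\alpha)$ by its degree and changes the height by $O(\log H(B))$. So we may assume that $B\in\cS$. By Lemma~\ref{basic}(2), we may also replace $N$ by a multiple prime to $D$ and assume that $N\ge5$.

The variety $B$ has purely toric reduction at each prime dividing $D$. Split these primes into pairs, and apply Proposition~\ref{transfer} once for each pair, starting from $J^D(N,1)$. We obtain $B'\in\cS$ and a non-zero homomorphism $\alpha'\colon J^1(N,D)\to B'$ with
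\[
\Delta(\alpha')\le\Delta(\alpha)\prod_{p\mid D}c_p\ll\Delta(\alpha)\,e^{\eps H(B)},
\]
where the last estimate is Proposition~\ref{tamagawa}. The curve $X^1(N,D)$ is covered by $X_1(ND)$. By Lemma~\ref{basic}(2) and Proposition~\ref{modular},
\[
\Delta(\alpha')\gg e^{(2-\eps)h(B')}.
\]
Finally, $h(B')=h(B)+O(\log H(B))$ by Corollary~\ref{sizes}, and $H(B)=h(B)+O(1)$. The theorem follows on renaming $\eps$. \qed

\section{Finiteness of quaternionic curves}\label{secfinite}

In this section, implied constants and the exponent $\kappa$ depend only on $g$ and $[k:\Q]$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X=X_1^D(N)$, and let $\varphi\colon X_k\to C$ be a morphism of degree $n\ge1$ onto a curve of genus $g\ge2$. The Riemann--Hurwitz and Gauss--Bonnet formulas give
\begin{equation}\label{RH}
4\pi n(g-1)\le\vol(X).
\end{equation}
Put $J=\Jac(X)$ and $A=\Jac(C)$. The maps $\varphi^*\colon A\to J_k$ and $\varphi_*\colon J_k\to A$ are dual to each other, and $\varphi_*\varphi^*=n$. Hence $|\varphi_*^\sigma|=\sqrt n$ for every embedding $\sigma\colon k\to\C$.

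\emph{Step 1: choice of a simple quotient.} The variety $J$ is isogenous to a product of $\Q$-simple varieties, and $\varphi^*$ has finite kernel. So there are homomorphisms $\alpha_i\colon J\to B_i$ over $\Q$, for $1\le i\le s$ with $s\le g$, such that each $B_i$ is $\Q$-simple, each $\alpha_i\varphi^*$ is non-zero, and the resulting map $A\to\prod_iB_{i,k}$ has finite kernel. Since
\[
\Hom_\Q(B_i,\mathrm{Res}_{k/\Q}A)=\Hom_k(B_{i,k},A)\ne0,
\]
we have $\dim B_i\le g[k:\Q]$. Order the $B_i$ so that $B=B_1$ has the largest height, and put $r=\dim B$ and $H=H(B)$. For some $A'$, the product $A\times A'$ is $k$-isogenous to $\prod_iB_{i,k}$. By Theorem~\ref{known}(1) and the lower bound for $\hst(A')$, we get $\hst(A)\ll H$.

\emph{Step 2: a homomorphism of small degree over $\Q$.} Consider the linear map
\[
\tau\colon\Hom_k(A,B_k)\to\Hom_\Q(J,B),\qquad\tau(\psi)=\sum_{\sigma\colon k\to\C}(\psi\varphi_*)^\sigma .
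\]
It is not identically zero. Indeed, for $\psi_1=\alpha_1\varphi^*$ we have
\[
\tau(\psi_1)\,\alpha_1^\vee=\sum_\sigma(\psi_1\psi_1^\vee)^\sigma,
\]
which is a sum of non-zero positive semidefinite homomorphisms $B^\vee\to B$.

Give $B$ a polarization over $\Q$ of degree $\ll H^\kappa$, and apply Lemma~\ref{short} to $A\times B_k$ with the product polarization. We find that $\Hom_k(A,B_k)\otimes\Q$ is spanned by homomorphisms $\psi$ with $|\psi^\sigma|\ll H^\kappa$ for all $\sigma$. For one of them, $\alpha=\tau(\psi)$ is non-zero, and $|\alpha|\ll\sqrt n\,H^\kappa$. By Lemma~\ref{basic}(3) and \eqref{RH},
\[
\Delta(\alpha)\le\frac{|\alpha|^{2r}}{\vol(X)^r}\ll H^\kappa .
\]

\emph{Step 3: conclusion.} Theorem~\ref{degree} with $\eps=1$ now gives $e^{h(B)}\ll H^\kappa$. Hence $H\ll1$, and all the $B_i$ have bounded height and dimension. By Theorem~\ref{known}(3), they have good reduction outside a finite set of primes that depends only on $g$ and $[k:\Q]$. Then $A$ has good reduction away from these primes as well. By Faltings' theorem \cite{Fal}, there are only finitely many principally polarized abelian varieties of dimension $g$ over $k$ with this property. By Torelli's theorem, there are only finitely many possibilities for $C$.
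\end{proof}

\begin{proof}[Proof of Corollary~\ref{gonality}]
We argue as in \cite{BGGP}. The spectral gap for congruence subgroups gives an absolute constant $c>0$ such that $X=X_1^D(N)$ has gonality at least $c\vol(X)$ \cite{Abr}. Suppose that $X$ maps with degree $n$ onto a curve of genus $g\ge2$ and gonality at most $G$. Then $c\vol(X)\le nG$, and \eqref{RH} gives $g-1\le G/(4\pi c)$. Now apply Theorem~\ref{main} to each of these values of $g$.
\end{proof}

\section{Examples}

\begin{example}
The Shimura curve $X_0^{26}(1)$ has genus two. Like every Shimura curve with $D>1$, it has no real points. It is therefore not dominated over $\Q$ by any $X_1(N)$, since $X_1(N)$ has a rational cusp. So already in genus two there are quaternionic curves that are not modular in the sense of \cite{BGGP}.
\end{example}

\begin{example}\label{sharp}
Let $E$ be a semistable optimal elliptic curve of conductor $M$, and let $\alpha$ come from its modular parametrization. The Manin constants of such curves are bounded (see \cite{Edi}), and $\nu_f\ll M^\eps$. By Lemma~\ref{basic} and Corollary~\ref{sizes}, we get $\Delta(\alpha)\ll e^{(2+\eps)h(E)}$. The heights of these curves are unbounded, so the exponent $2$ in Theorem~\ref{degree} is optimal.
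\end{example}

\begin{example}
The three elliptic curves of conductor $11$ form a path of length two under isogenies of degree $5$. The values of $\Phi_{11}$ along this path are $1,5,1$. Thus the two ends of the path do not control the maximum, and the third variety in Proposition~\ref{tamagawa} is needed in our construction.
\end{example}

\begin{example}\label{depleted}
Let $f$ be the newform of level $11$, and let $S$ be a finite set of primes. The oldform obtained from $f$ by deleting the terms whose index is divisible by a prime of $S$ has integer coefficients and leading term $q$. By the computation in \eqref{RS}, its normalized squared norm is
\[
\nu_f\prod_{p\in S}\Bigl(\sum_{j\ge0}\frac{a_{p^j}^2}{p^{2j}}\Bigr)^{-1}.
\]
This tends to zero as $S$ exhausts the primes, because $\sum_pa_p^2/p^2$ diverges. Integrality of Fourier coefficients alone therefore gives no bound that is uniform in $N$. In the notation of \eqref{expansion}, this form has $\gamma_{p^2}=1/p$ for $p\in S\setminus\{11\}$. It is such denominators that Lemma~\ref{integral} excludes.
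\end{example}

\end{document}
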